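\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\Ric{\mathrm{Ric}}\def\Rm{\mathrm{Rm}}
\def\tr{\operatorname{tr}}\def\dv{\operatorname{div}}
\def\e{\varepsilon}\def\R{\mathbb{R}}
\def\cR{\mathcal{R}}\def\cM{\mathcal{M}}\def\cG{\mathcal{G}}
\def\fn{\mathfrak{n}}\def\la{\langle}\def\ra{\rangle}

\begin{document}
\title[Non-negative curvature and Ricci pinching]{Manifolds with non-negative sectional curvature and pinched Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete non-compact manifold of dimension at least three with non-negative sectional curvature and pinched Ricci curvature is flat. We assume no upper curvature bound, no volume growth, and no condition preserved by Ricci flow. If the pinching holds only outside a compact set, then the curvature vanishes outside that set.
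\end{abstract}
\maketitle

\section{Introduction}

The Bonnet--Myers theorem deduces compactness from a positive lower bound on the Ricci curvature. Such a bound fixes a length scale. Hamilton asked whether it can be replaced by the scale-free condition $\Ric\geq\e\cR g$, where $\cR\geq 0$ is the scalar curvature.

In dimension three, Lee and Topping \cite{LT1}, building on Lott \cite{Lott} and Deruelle--Schulze--Simon \cite{DSS1}, proved that a complete manifold pinched in this way is flat or compact. In higher dimensions that statement fails, as the Eguchi--Hanson metric shows, so a further hypothesis is needed; see \cite{Ni} for the history of the problem. The classical choice is non-negative sectional curvature, under which Chen and Zhu \cite{CZ} first treated three-manifolds of bounded curvature. We show that it suffices in every dimension.

\begin{thm}\label{main}
Let $(M^n,g)$, $n\geq3$, be a complete connected Riemannian manifold with non-negative sectional curvature. If $\Ric\geq\e\cR g$ for some $\e>0$, then $M$ is flat or compact.
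\end{thm}

Earlier results in general dimension pinch much more than the Ricci tensor. Extending a theorem in \cite{CZ}, Ni and Wu \cite{NW} obtained the conclusion when
\begin{enumerate}
\item the curvature is bounded, and
\item the curvature operator is at least $\e\cR\geq0$.
\end{enumerate}
Brendle and Schoen \cite{BS} weakened (2) to PIC2 pinching. Lee and Topping \cite{LT2} dispensed with the upper bound, assuming that
\begin{enumerate}
\item the complex sectional curvature is non-negative, and
\item the curvature is PIC1 pinched.
\end{enumerate}
After the case of Euclidean volume growth was settled in \cite{DSS2}, Deruelle, Lee, Schulze, Simon and Topping \cite{DLSST} showed that PIC1 pinching alone is enough. All of these proofs depend on the invariance of the hypotheses under Ricci flow, which ours lack when $n\geq4$.

Pinching of the Ricci tensor alone has recently been understood for K\"ahler metrics, by Liu--Ni \cite{LN}, Yin \cite{Yin} and Deng--Ji \cite{DJ}. The last paper also treats Riemannian four-manifolds with $\e>\frac16$. One theorem in \cite{LN} assumes positive bisectional curvature, non-negative sectional curvature, and pinching only near infinity. We too need the pinching only near infinity.

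\begin{thm}\label{strong}
Let $(M^n,g)$, $n\geq3$, be complete, connected and non-compact, with non-negative sectional curvature. Suppose that $\Ric\geq\e\cR g$ outside a compact set $K$, for some $\e>0$. Then $g$ is flat outside $K$.
\end{thm}

\begin{rem}
Both theorems fail for $n=2$, where pinching is automatic. In Theorem \ref{strong} the curvature need not vanish on $K$: take the product of a flat torus and a convex surface with a flat conical end. For $n=3$, Theorem \ref{main} is contained in \cite{LT1}. For $n\geq4$ it contains the results quoted from \cite{NW,BS,LT2}, and its hypotheses neither imply nor follow from PIC1 pinching. We make no claim about Ricci pinching without a sign on the sectional curvature.
\end{rem}

\begin{proof}[Proof of Theorem \ref{main}]
If $M$ is non-compact, apply Theorem \ref{strong} with $K=\emptyset$.
\end{proof}

\section{Strategy of the proof}

Throughout, $M$ is as in Theorem \ref{strong}, with $\e\leq\frac1n$, and we suppose for a contradiction that $\cR>0$ somewhere outside $K$. Then $M$ contains no line, since a splitting would give $\Ric$ a kernel everywhere. Fix $p\in M$ and put
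\[
r=d(p,\cdot),\quad V(s)=\operatorname{vol}B(p,s),\quad \cM(s)=\int_{B(p,s)\setminus K}\cR,\quad \Theta(s)=\frac{s^2\cM(s)}{V(s)}.
\]
The main step is to show that the curvature is negligible at some arbitrarily large scales, even if $M$ collapses at infinity.

\begin{thm}\label{small}
Under these assumptions, $\liminf_{s\to\infty}\Theta(s)=0$.
\end{thm}

We then show that $\Theta$, once small, must be smaller still at smaller scales, which is a contradiction. This comes from the Einstein tensor $G=\frac12\cR g-\Ric$. It is divergence free, and $G\geq0$ because $G(e,e)$ is a sum of sectional curvatures. So it obeys a monotonicity formula like that of a stationary varifold of codimension two \cite{All}, and pinching improves the exponent. Precisely, outside $K$, for every subspace $E$ of dimension $m\geq2$ and every unit vector $e$,
\begin{equation}\label{alg}
\tr_EG\geq\e\cR,\qquad \tr_EG\geq(m-2+2\e)\,G(e,e).
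\end{equation}
Indeed, $\tr_EG\geq\big(\frac{m-2}2+(n-m)\e\big)\cR$ and $G(e,e)\leq(\frac12-\e)\cR$.

In Section \ref{apriori} we use \eqref{alg} to show that, far out, balls of radius comparable to $r$ unwrap to almost Euclidean balls with H\"older controlled metrics. In Section \ref{blow} we pass to limits, which carry a nilpotent algebra of Killing fields describing the collapse. In Section \ref{exist} we examine these fields near the vertex of the asymptotic cone. If they all vanish linearly there, some limit is itself a cone, and pinching makes it flat. Otherwise they give rise to harmonic one-forms, and Bochner's formula forces flatness.

Several ideas are borrowed. The contracted Bianchi identity is applied to Ricci pinching, with $L^2$ estimates, in \cite{DJ}. Local unwrapping is used for pinching problems in \cite{Lott,DLSST}, and for asymptotically flat ends in \cite{PT}. Lemma \ref{harm} follows Anderson's blow-up argument \cite{And}, and Bochner formulas for the volume of collapsed orbits appear in \cite{NT}.

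We use the following standard consequences of non-negative curvature; see for example \cite{Kas}. We have $|\Rm|\leq C\cR$ and $\nabla^2\frac{r^2}2\leq g$. The Busemann function
\[
b=\lim_{s\to\infty}\big(s-d(\cdot,\partial B(p,s))\big)
\]
is convex and $1$-Lipschitz, and $b/r\to1$ at infinity. Every point starts a ray along which $b$ grows with unit speed. Convexity along segments from $p$ gives $\la\nabla b,\nabla r\ra\geq b/r$ almost everywhere, so
\begin{equation}\label{br}
|\nabla b-\nabla r|\to0\quad\text{at infinity}.
\end{equation}
Finally, $M$ has a unique asymptotic cone $X$, the metric cone over the connected space of asymptotic classes of rays. We write $k=\dim X$. Hessians of semiconvex and semiconcave functions are understood as measures.

\section{A priori estimates for pinched metrics}\label{apriori}

A \emph{$\delta$-lift of radius $s$ at $x$} consists of a smooth Riemannian manifold $A$, a local isometry $\pi:A\to M\setminus K$, and a $(1+\delta)$-bi-Lipschitz identification of $A$ with the Euclidean ball $B_s\subset\R^n$, such that $\pi(0)=x$.

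A curve starting at $\pi(z)$ lifts uniquely from $z$ if it is shorter than the distance from $z$ to the boundary of $A$. Suppose that $z\in A$ and $z'\in A'$ lie over the same point, at distance more than $10t$ from the boundaries. Lifting the images of the Euclidean segments from $z$ gives a local isometry $B(z,t)\to A'$ over $M$ taking $z$ to $z'$. The same construction in reverse shows that it is injective. We call it a \emph{deck map}. A deck map is determined by its value at one point.

Our first estimate says that curvature cannot concentrate on a lift.

\begin{lma}\label{morrey}
There are $\delta_1,L>0$, depending only on $n$ and $\e$, such that if $A$ is a $\delta_1$-lift and $B(x,Lt)\Subset A$, then
\[
\int_{B(x,t/2)}\cR\leq2^{-(n-2+\e)}\int_{B(x,t)}\cR.
\]
\end{lma}

\begin{proof}
Scale so that $t=1$, centre the Euclidean coordinates $y$ at $x$, and put $\varrho=d(x,\cdot)$. Write $\Psi$ for any quantity that becomes arbitrarily small when $L$ is large and $\delta_1$ is then small. Let $q_a^\pm$ have coordinates $\pm\frac L{100}e_a$, and let $f_a^\pm=d(q_a^\pm,x)-d(q_a^\pm,\cdot)$. On $B(x,1)$ we have $|f_a^\pm\mp y^a|\leq\Psi$ and $\nabla^2f_a^\pm\geq-\Psi g$.

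At a point of $B(x,1)$, consider the directions to the points $q_a^\pm$ and, if $\varrho\geq\frac12$, the direction to $x$. The angles between them are within $\Psi$ of their Euclidean values. The lower bounds are Toponogov's theorem, and the upper bounds follow because the directions to $q_a^+$ and $q_a^-$ are nearly opposite. Hence $w=\frac14\sum_{a,\pm}(2+f_a^\pm)^2$ satisfies
\[
\nabla^2w\geq(1-\Psi)g\ \text{ on }B(x,1),\qquad |\nabla w-\varrho\nabla\varrho|\leq\Psi\ \text{ where }\tfrac12\leq\varrho\leq1.
\]
Let $F(s)=\int_{B(x,s)}\tr G$, which is a constant multiple of $\int_{B(x,s)}\cR$. Since $\dv G=0$ and $G\geq0$, inequality \eqref{alg} with $m=n$ gives, for almost every $s\in[\frac12,1]$,
\[
(1-\Psi)F(s)\leq\int_{\partial B(x,s)}G(\nabla w,\nabla\varrho)\leq\Big(\frac s{n-2+2\e}+\Psi\Big)F'(s).
\]
So $sF'\geq(n-2+\e)F$, and we integrate.
\end{proof}

Next we turn this decay into regularity. Put $\beta=\e/2$.

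\begin{lma}\label{harm}
There are $\delta_0,c,C>0$ with the following property. On a $\delta_0$-lift of radius $1$, each ball of radius $c$ centred in $B_{1/2}$ satisfies $\int\cR\leq C$ and has harmonic coordinates with $C^{-1}\leq(g_{ab})\leq C$ and $\|g_{ab}\|_{C^{2\beta}}\leq C$. These metrics form a precompact family in $C^\beta\cap W^{1,2}$.
\end{lma}

\begin{proof}
First suppose that a unit ball in a $\delta_1$-lift has harmonic coordinates $x^a$ with $\frac12\leq(g_{ab})\leq2$ and $[g_{ab}]_\beta\leq1$. We prove the estimates in its interior. Bochner's formula reads
\begin{equation}\label{boch}
\tfrac12\Delta g^{ab}=\la\nabla^2x^a,\nabla^2x^b\ra+\Ric(\nabla x^a,\nabla x^b).
\end{equation}
Take the trace and integrate against a cut-off function $\phi(x)$, for which $\Delta\phi=g^{ab}\phi_{ab}$ is bounded. By pinching, this gives an interior bound on $\int\cR$. Lemma \ref{morrey} then gives $\int_{B(y,s)}\cR\leq Cs^{n-2+2\beta}$.

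Now test \eqref{boch} against $\phi^2(g^{ab}-g^{ab}(y))$, where $\phi$ is a cut-off function on $B(y,2s)$. The oscillation of $g^{ab}$ there is at most $Cs^\beta$, and $|\nabla^2x^a|\leq C|\partial g|$. For small $s$ the quadratic term is therefore absorbed, leaving
\[
\int_{B(y,s)}|\partial g|^2\leq Cs^{n-2+2\beta}.
\]
So the right side of \eqref{boch} has integral at most $Cs^{n-2+2\beta}$ in absolute value over $s$-balls. For a divergence form equation with H\"older coefficients, this implies an interior $C^{2\beta}$ bound; see \cite{Lie}. If such metrics $g_i$ converge uniformly to $g$, then testing against $\phi^2(g_i^{ab}-g^{ab})$ shows that they converge strongly in $W^{1,2}$.

It remains to bound from below the radius $r_h$ on which coordinates with the assumed bounds exist, in scale-invariant form. If no $\delta_0$ and $c$ work, take $\delta_i$-lifts with $\delta_i\to0$. Choose points $x_i$ that nearly minimise the ratio of $r_h$ to the distance from the boundary, and rescale so that $r_h(x_i)=1$. Then $r_h\geq\frac14$ on larger and larger balls. By the first part, a subsequence converges in $C^{\beta'}$ for every $\beta'<2\beta$. The limit is isometric to $\R^n$ because $\delta_i\to0$. By Schauder theory, the harmonic functions with Euclidean boundary values on a large ball converge in $C^{1,\beta'}$ to the Euclidean coordinates. Hence $r_h(x_i)\to\infty$, a contradiction.
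\end{proof}

On a limit of lifts, we write $\bar\cR$ for the weak limit of the measures $\cR\,dV$. By Schauder theory, a solution of $\Delta w=\text{const}$ on the limit is locally a $C^1$ limit of solutions of the same equation on the lifts. Pinching now gives a criterion for flatness.

\begin{lma}\label{crit}
On a limit of $\delta_0$-lifts, suppose that $\Delta w=\lambda$ is constant, that $\frac12\Delta|\nabla w|^2=\lambda^2/n$, and that $\nabla w\neq0$. Then $\bar\cR=0$. Wherever $\bar\cR=0$, the limit is smooth and flat.
\end{lma}

\begin{proof}
The approximating solutions satisfy $\frac12\Delta|\nabla w_i|^2\geq\lambda^2/n+\e\cR|\nabla w_i|^2$, and the first claim follows in the limit. If $\bar\cR=0$, then $\Rm\to0$ in $L^1$. By strong $W^{1,2}$ convergence, the limit metric solves \eqref{boch} with no Ricci term, so it is smooth. For the same reason its curvature is the distributional limit of $\Rm$, which is zero.
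\end{proof}

We can now produce lifts of the largest possible order of size.

\begin{prop}\label{lifts}
There is $\kappa>0$ such that every $x$ with $r(x)$ large has a $\delta_0$-lift of radius $\kappa r(x)$.
\end{prop}

\begin{proof}
Let $\ell(x)$ be the supremum of the radii of $\delta_0$-lifts at $x$. It is locally bounded below outside $K$. Suppose that $\ell/r\to0$ along a divergent sequence. By point-picking and rescaling we obtain points $y_i$ with $\ell(y_i)=1$ and $r(y_i)\to\infty$, and with $\ell\geq\frac14$ on larger and larger balls about $y_i$.

Take lifts at points within bounded distance of $y_i$, and pass to a limit. By \eqref{br}, the functions $b-b(y_i)$ and $r-r(y_i)$ have the same limit $w$. Since $\Delta b\geq0$ and $\Delta r\leq(n-1)/r$, it is harmonic. The rays along which $b$ has unit slope show that $|\nabla w|=1$. By Lemma \ref{crit}, the limit is flat. Being bi-Lipschitz close to a Euclidean ball, it contains a Euclidean ball of definite radius $c$ about its centre. So at all such points there are $o(1)$-lifts of radius $c$, whose harmonic coordinates are asymptotically Euclidean.

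Put $\tau=c/1000$. We claim that $o(1)$-lifts $W$ of radius $s\geq c$ at $y_i$ yield, along a subsequence, $o(1)$-lifts of radius $s+\tau$. Choose finitely many points $p_a\in B_{s-\tau}\subset W$ such that the Euclidean balls $B(p_a,3\tau)$ cover $\bar B_{s+\tau}$. Let $A_a$ be a lift of radius $c$ at $\pi(p_a)$. If $|p_a-p_b|\leq20\tau$, lift the image of the segment $[p_a,p_b]$ to $A_a$, starting from its centre. The endpoint lies over $\pi(p_b)$, so it determines a deck map $\phi_{ab}$ from the central $50\tau$-ball of $A_b$ into $A_a$.

If $p_a,p_b,p_c$ are pairwise within $20\tau$, then the image of the filled triangle that they span lifts to $A_a$. Hence $\phi_{ab}\phi_{bc}=\phi_{ac}$ exactly. The central $4\tau$-balls of the $A_a$ therefore glue to a manifold with a local isometry to $M$. It is Hausdorff because the $\phi_{ab}$ are defined on larger balls.

Normalise the harmonic coordinates of $A_a$ by a rigid motion, so that near its centre they agree asymptotically with the coordinates of $W$ near $p_a$. Then each $\phi_{ab}$ converges to the identity. The convergence is $C^1$, since the components of $\phi_{ab}$ are harmonic. Patching these coordinates by a partition of unity gives an $o(1)$-lift of radius $s+\tau$, as claimed.

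After finitely many steps we have lifts of radius $2$ at $y_i$, contradicting $\ell(y_i)=1$.
\end{proof}

The last lemma of this section bounds the curvature of annuli from below.

\begin{lma}\label{lower}
There are $c,C>0$ such that, for all large $s$:
\begin{enumerate}
\item[(a)] $\cM(4s)-\cM(s)\geq cs$;
\item[(b)] if $k\geq2$, then $\cM(s)\leq C\big(\cM(2s)-\cM(s)\big)$.
\end{enumerate}
\end{lma}

\begin{proof}
(a) Let $U\Subset M\setminus K$ be a non-empty open set on which $\cR>0$. Choose a convex function $\phi$ with $0<\phi'\leq1$, and with $\phi''>0$ on $b(U)$. Then
\[
\nu=\dv\big(G\nabla\phi(b)\big)=\phi''G(\nabla b,\nabla b)+\phi'\la G,\nabla^2b\ra
\]
is a non-negative measure. We claim that $\nu(U)>0$.

If not, both terms vanish at almost every point $x\in U$ at which $b$ is twice differentiable. By \eqref{alg} with $m=2$, the kernel of $G$ at $x$ is then exactly the span of $\nabla b$. So $\nabla^2b$ vanishes on $\nabla b^\perp$. It also vanishes in the direction of the ray $\gamma$ from $x$ along which $b$ is linear. Thus $\Delta b(x)=0$. However, $b(x)+t-d(\gamma(t),\cdot)$ supports $b$ from below at $x$, and the second variation formula gives
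\[
\Delta b(x)\geq\int_0^t\Big(1-\frac\sigma t\Big)^2\Ric(\gamma',\gamma')\,d\sigma-\frac{n-1}t.
\]
This is positive for large $t$, which proves the claim.

Testing $\nu$ against a cut-off function of $b$ gives $\nu(U)\leq\frac Cs\int_{\{s<b<2s\}}\cR$. Since $b\leq r$ and $b/r\to1$, we obtain (a).

(b) Since $k\geq2$, there are three rays representing distinct points of the cross-section of $X$. Let $b_1,b_2,b_3$ be their Busemann functions. By Toponogov's theorem, the unit vectors $\nabla b_a$ make pairwise angles at least $c$ almost everywhere on $M$. So two of them make an angle bounded away from both $0$ and $\pi$. By \eqref{alg}, $\sum_aG(\nabla b_a,\nabla b_a)\geq c\cR$ outside $K$.

On $B(p,2s)$, the function $w=\sum_a(b_a+2s)^2$ is therefore convex, with $|\nabla w|\leq Cs$, and with $\la G,\nabla^2w\ra\geq c\cR$ outside $K$. Test $\dv(G\nabla w)$ against a cut-off function of $r$.
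\end{proof}

\section{Blow-down lemmas}\label{blow}

Given $s_i\to\infty$, let $M_i=(M,s_i^{-2}g)$, and let $V_i$ be the volume of its unit ball about $p$. After passing to a subsequence, $M_i\to X$, and the measures $V_i^{-1}dV$ converge to a doubling measure $\mu$ without atoms. We write $r$ also for the distance from the vertex $o$, and from now on $B_s=\{r<s\}\subset X$.

Near each point of $X^*=X\setminus\{o\}$, the lifts of Proposition \ref{lifts} subconverge to a \emph{chart} $\pi:A\to X^*$. The deck maps subconverge in $C^1$, and their limits form a closed pseudogroup $\cG$ of local isometries between charts. Each $\pi$ is a local submetry whose fibres are $\cG$-orbits.

We call this whole structure a \emph{blow-down}. By a diagonal argument, rescalings and limits of blow-downs are blow-downs. A blow-down is \emph{flat} over a set if $\bar\cR=0$ there.

We begin by recalling the structure of $\cG$. We reduce $\kappa$ when necessary, and for a vector field $Z$ we put $\|Z\|_x=r(x)^{-1}\sup_{B(x,\kappa r(x))}|Z|$.

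\begin{lma}\label{group}
\begin{enumerate}
\item[(a)] The elements of $\cG$ near the identity are the flows of a nilpotent Lie algebra $\fn$ of $C^1$ Killing fields, which continue uniquely along paths.
\item[(b)] For $Z,Z'\in\fn$ we have $\|[Z,Z']\|_x\leq C\|Z\|_x\|Z'\|_x$, and $\|Z\|_y\leq C\|Z\|_x$ if $d(x,y)\leq\kappa r(x)$. If $Z$ vanishes along a curve, then its norms at all points of the curve are comparable. The constants are independent of the blow-down.
\item[(c)] Isotropy subalgebras are central. They are trivial outside a locally finite union of $C^1$ submanifolds of codimension at least two.
\item[(d)] Call $x$ \emph{regular} if the tangent cone of $X$ at $\pi(x)$ is $\R^k$. Regular points form an open set, whose complement is a locally finite union of $C^1$ submanifolds of positive codimension. Near a regular point, the isotropy subalgebras are trivial and $\pi$ is the quotient by $\fn$.
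\end{enumerate}
\end{lma}

\begin{proof}
Multiply $g$ by a smooth function comparable to $(1+r)^{-2}$, with logarithmic gradient $O(1/r)$. By Lemma \ref{harm} and Proposition \ref{lifts}, every point of the resulting complete manifold has an immersed harmonic chart of definite size, with a uniform H\"older bound on the metric. By Petersen--Wei--Ye \cite[Theorem 1.1]{PWY}, such a metric is uniformly equivalent to a metric $\hat g$ whose curvature and its derivatives are bounded. The deck maps preserve $\hat g$, and its pull-backs to the lifts have bounded geometry.

For sequences of bounded curvature, Fukaya \cite[\S3]{Fuk} proves that the limit of the local deck groups is a Lie group germ with nilpotent identity component; see also \cite{CFG}. This gives (a). The fields are $C^{1,\beta}$ in harmonic coordinates, because their components are harmonic. They are also Killing for the limit of $\hat g$, so they are controlled by their $1$-jets through the Jacobi equation. Along the zero set of a Killing field, its covariant derivative has constant length. These facts give (b).

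If $Z(x)=0$, then the flow of $Z$ preserves $\|\cdot\|_x$. As $\operatorname{ad}Z$ is nilpotent, it must vanish. The rest of (c) and (d) follows from the slice theorem, since non-trivial fixed sets of tori have even codimension. Here we use that the tangent cone at $\pi(x)$ is the quotient of the normal space of the orbit by the isotropy group. This quotient is Euclidean only if the action is trivial.
\end{proof}

Next we explain how to integrate over $X$ while computing in charts.

\begin{lma}\label{integ}
Let $\Omega\Subset X^*$. There are finitely many charts $A_a$ and non-negative $C^1$ weights $\chi_a$ on them with the following properties. For an invariant measure $\nu$ supported over $\Omega$, put $\int_X\nu=\sum_a\int\chi_a\,d\nu$.
\begin{enumerate}
\item[(a)] If $f_i$ are functions on $M_i$ supported over $\Omega$, and $f_i\,dV\to\nu$ on the lifts, then $\int_X\nu=\lim V_i^{-1}\int_{M_i}f_i$. In particular, the Riemannian volume of the charts descends to $\mu$.
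\item[(b)] Let $W$ be an invariant vector field supported over $\Omega$, whose divergence is a measure. Suppose that $W\in L^2$, or that $W=\bar G(W')$, where $W'$ is continuous and invariant and $\bar G$ is a weak limit of multiples of $G\,dV$. Then $\int_X\dv W=0$.
\end{enumerate}
\end{lma}

\begin{proof}
Take cut-off functions $\eta_a$, smooth in harmonic coordinates, such that the interiors of the sets $\{\eta_a=1\}$ project onto a neighbourhood of $\bar\Omega$. On $M_i$ put $\sigma_i(x)=\sum_a\sum_{\pi(z)=x}\eta_a(z)$.

Using deck maps, the number of points of $\pi^{-1}(x)$ within a fixed small distance $t$ of one of them is comparable to $t^n/\operatorname{vol}B(x,t)$. Hence $V_i\sigma_i$ is bounded above and below near $\Omega$, and is bounded in $C^{1,\beta}$ on the lifts. So $\chi_{a,i}=\eta_a/(V_i\sigma_i)$ subconverges in $C^1$ to some $\chi_a$. The sum of the $\chi_{a,i}$ over each fibre is the constant $V_i^{-1}$. This proves (a), and shows that
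\[
\sum_a\int\la\nabla\chi_{a,i},W_i\ra=0\quad\text{for every vector field $W_i$ on $M_i$ supported near }\Omega.
\]
Given an invariant field on the charts, transplant it to the lifts and average it over the fibres with the weights $V_i\chi_{a,i}$. By invariance, the resulting fields on $M_i$ converge on the lifts to the given field. The convergence is uniform if the field is continuous, and in $L^2$ if it is in $L^2$. Applying this to $W$ or $W'$ and passing to the limit proves (b).
\end{proof}

On the charts, put $u=r^2/2$. It is $1$-concave, and it is convex because $r$ is also the limit of the rescaled Busemann functions. So $u$ is $C^1$, $0\leq\Delta u\leq n$, and $|\nabla r|=1$.

Let $\Phi_t$ be the flow of $\nabla u$, continued from chart to chart by $\cG$. It commutes with $\cG$ and covers the dilation of $X$ by $e^t$. By the first variation formula, nearby points satisfy
\begin{equation}\label{dist}
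d(x,y)\leq d(\Phi_tx,\Phi_ty)\leq e^td(x,y)\qquad(t\geq0).
\end{equation}
Hence, for $Z\in\fn$, along the flow lines
\begin{equation}\label{mono}
|Z|\text{ is non-decreasing and }|Z|/r\text{ is non-increasing.}
\end{equation}
A curve in a chart is \emph{horizontal} if it has the same length as its projection. Among regular points this means that it is orthogonal to the orbits, and horizontal lifts are then unique.

\begin{lma}\label{horiz}
Every short Lipschitz curve from $\pi(x)$ has a lift $c$ from $x$ such that $\Phi_t\circ c$ is horizontal for all $t\leq0$. Every point near $x$ has the form $\exp(Z)hy$, where $Z\in\fn$ is small, $h\in\cG$ fixes $x$, and $y$ is the endpoint of such a lift.
\end{lma}

\begin{proof}
For $T<0$, lift the dilated curve horizontally from $\Phi_Tx$, and flow it outwards. By \eqref{dist}, its length grows no faster than that of its projection, so it stays horizontal. Let $T\to-\infty$ and apply the Arzel\`a--Ascoli theorem.

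For the second claim, apply the first to a short geodesic in $X$ ending at the projection of the given point. That point and $y$ are then related by an element of $\cG$ which moves $x$ very little. Such an element is close to the isotropy group of $x$.
\end{proof}

Finally, we describe flat blow-downs near the vertex.

\begin{lma}\label{flat}
Suppose that a blow-down is flat over $B_1\setminus\{o\}$. Then there is an integer $m\geq k$ such that, where $r$ is small, $u$ is smooth and
\[
\nabla^2u=\Pi+O(r),
\]
with $\Pi$ an invariant field of orthogonal projections of rank $m$. Moreover, $\mu(B_s)$ is comparable to $s^m$ for small $s$. If $m\geq3$, then $k\geq2$.
\end{lma}

\begin{proof}
Develop a small chart about $x$ into $\R^n$. Then $\fn$ generates a connected group $N$ of Euclidean motions. The flow line through a point $z$ develops to the straight line $f(z)+e^t\nabla u(z)$, where $f(z)=z-\nabla u(z)$. The map $f$ is equivariant. It is constant along the curves $c$ of Lemma \ref{horiz}, because the length of $\Phi_t\circ c$ tends to zero as $t\to-\infty$. By that lemma, $f$ maps a neighbourhood of $x$ into a small piece of the single orbit $O=Nf(x)$.

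For $Z\in\fn$ we have $Z(z)\perp\nabla u(z)$, since $u$ is invariant. Also $Z(z)-Z(f(z))\perp\nabla u(z)$, since $Z$ is a Euclidean Killing field. So $z-f(z)$ is normal to $O$ at $f(z)$.

The submanifold $O$ is homogeneous, and by connectedness its congruence class is the same for all charts over $B_1\setminus\{o\}$. Let $m$ be its codimension. Wherever $r$ is less than a fixed small constant, $r$ is therefore the distance from the local piece of $O$. This gives the formula for $\nabla^2u$, with $\Pi$ the projection onto the normal space of $O$.

Lemma \ref{integ}, applied to $\phi(r)\nabla u$, now gives $s\frac d{ds}\mu(B_s)=(m+O(s))\mu(B_s)$. So $\mu(B_s)$ is comparable to $s^m$.

Orbits in the chart have dimension at least $\dim O$, so $k\leq m$. If $k=1$, then the stabiliser of $f(x)$ has an open orbit in the unit normal sphere $S^{m-1}$. A connected nilpotent subgroup of $SO(m)$ lies in a torus, so $m\leq2$.
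\end{proof}

\section{Existence of a flat blow-down}\label{exist}

We now come to the heart of the proof.

\begin{prop}\label{key}
There is a blow-down that is flat over all of $X^*$ and satisfies $\mu(B_s)\leq s^{5/2}$ for $s\leq1$.
\end{prop}

\begin{proof}
\emph{Step 1: the choice of scales.} By Lemmas \ref{harm} and \ref{integ}, we have $\cM(4s)-\cM(s)\leq CV(s)/s^2$ for large $s$. Lemma \ref{lower}(a) then gives $V(s)\geq cs^3$. So there are $s_i\to\infty$ such that $s_i$ maximises $V(s)/s^{5/2}$ over $[1,s_i]$. The corresponding blow-down satisfies
\begin{equation}\label{vol}
\mu(B_s)\leq s^{5/2}\qquad(s\leq1).
\end{equation}

\emph{Step 2: the fields that vanish linearly at the vertex.} Put
\[
\fn_1(x)=\Big\{Z\in\fn:\ \sup_{t\leq0}\|Z\|_{\Phi_tx}<\infty\Big\},\qquad \fn'=\fn_1(x)+[\fn,\fn].
\]
By Lemma \ref{group}(b), $\fn_1(x)$ is a subalgebra. It contains the isotropy subalgebra at $x$, whose elements vanish along the flow line through $x$.

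If $y$ is the endpoint of a curve $c$ from Lemma \ref{horiz}, then $\Phi_tx$ and $\Phi_ty$ remain at distance $O(e^t)$. Hence $\fn_1(y)=\fn_1(x)$. Also $\fn_1(hy)=h_*\fn_1(y)$ for $h\in\cG$, and $\exp(Z)$ acts trivially on $\fn/[\fn,\fn]$. Lemma \ref{horiz} therefore shows that $\fn'$ is locally independent of $x$, and that it is preserved by $\cG$.

\emph{Step 3: the case $\fn'=\fn$.} Since $\fn$ is nilpotent, in this case $\fn_1=\fn$. Let $U\subset X^*$ be a small ball of regular points. Over $U$, and for $t\leq0$, the map $\Phi_t$ multiplies lengths along the orbits by at most $Ce^t$, and it covers the dilation by $e^t$. So its Jacobian, which equals $\exp\int_0^t\Delta u\circ\Phi_\sigma\,d\sigma$, is at most $Ce^{nt}$. By Lemma \ref{integ}(b), this is also the Jacobian of the dilation with respect to $\mu$. Thus $\mu(e^tU)\leq Ce^{nt}$, and by doubling $\mu(B_s)\leq Cs^n$ for $s\leq1$.

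By Bishop--Gromov, $\mu(B_s)/s^n$ has a finite positive limit as $s\to0$. Blowing up at the vertex gives a new blow-down, with $\mu(B_s)=s^n$ for all $s$. On it,
\[
\int_X\phi(r)(n-\Delta u)\,d\mu=\int_X(n\phi+r\phi')\,d\mu=0
\]
for all $\phi\in C_c^1(0,\infty)$. So $\Delta u=n$. As $|\nabla u|^2=2u$, Lemma \ref{crit} shows that this blow-down is flat. It satisfies \eqref{vol} because $n\geq3$.

\emph{Step 4: harmonic one-forms.} From now on $\fn'\neq\fn$. Let $\xi\in\fn^*$ vanish on $\fn'$. Where the isotropy subalgebra is trivial, define a continuous one-form $\omega$ by
\[
\omega(Z)=\xi(Z)\ \text{ for }Z\in\fn,\qquad \omega=0\ \text{ on vectors orthogonal to the orbits}.
\]
It is invariant under $\fn$, because $\xi$ vanishes on commutators. We claim that $\omega$ is locally bounded, closed and coclosed on the whole chart.

For boundedness, fix any $x$. The flow line of $Z$ through $x$ depends only on the class of $Z$ modulo the isotropy subalgebra, since that subalgebra is central. So if $Z(x)\neq0$, it leaves a fixed ball about $x$ within time $C/|Z(x)|$. On the other hand,
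\[
d(\exp(\sigma Z)x,x)\leq2d(x,y)+\sigma|Z(y)|.
\]
Hence $|Z(x)|\leq C|Z(y)|$ for all $y$ near $x$ and all $Z\in\fn$. As $\xi$ vanishes on the isotropy subalgebra at $x$, we obtain $|\xi(Z)|\leq C|Z(x)|\leq C|Z(y)|$. This bounds $\omega$ near $x$.

For closedness, first note that, locally uniformly over regular points $x$,
\begin{equation}\label{free}
|Z(\Phi_tx)|\geq c\,r(\Phi_tx)\,\|Z\|_{\Phi_tx}\qquad(t\leq0,\ Z\in\fn).
\end{equation}
Otherwise we could rescale and pass to a limit. This would give a blow-down with a non-trivial isotropy subalgebra over a point where $X$ has tangent cone $\R^k$, contrary to Lemma \ref{group}(d).

Now take a loop $\gamma$ of very small length $\ell$, based at a regular point $x$. The horizontal lift $c$ of $\pi\circ\gamma$ from $x$ ends at $\exp(Z)x$, for a small $Z\in\fn$. Write $\gamma(\sigma)=h(\sigma)c(\sigma)$, with $h(\sigma)$ near the identity. Since $\xi$ is a character, this gives $\int_\gamma\omega=-\xi(Z)$.

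By Lemma \ref{horiz}, the curve $\Phi_t\circ c$ has length at most $e^t\ell$. As long as $\|Z\|_{\Phi_tx}$ is less than a fixed small constant, this curve joins $\Phi_tx$ to $\exp(Z)\Phi_tx$, and then \eqref{free} gives $\|Z\|_{\Phi_tx}\leq C\ell$. By continuity in $t$, this bound holds for all $t\leq0$. Thus $Z\in\fn_1(x)$, and $\int_\gamma\omega=0$.

So $\omega$ is closed on the regular set. By Lemma \ref{group}(c) and (d), it is closed on the whole chart. Indeed, a continuous closed form stays closed across a $C^1$ hypersurface, and a bounded one stays closed across a submanifold of codimension at least two.

For coclosedness, work where the isotropy subalgebra is trivial. The vector field dual to $\omega$ is tangent to the orbits and invariant. On each orbit its flow is therefore a right translation. Nilpotent groups are unimodular, so this flow preserves volume. The equation $\dv\omega=0$ extends across the remaining set as before. This proves the claim.

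\emph{Step 5: Bochner's formula.} Let $\xi_1,\dots,\xi_j$ be a basis of the annihilator of $\fn'$. By Step 4, the corresponding forms are locally $d\theta_1,\dots,d\theta_j$, with $\theta_a$ harmonic and hence $C^1$. They are everywhere independent, since $d\theta_a(Z)=\xi_a(Z)$. Put
\[
H_{ab}=\la\nabla\theta_a,\nabla\theta_b\ra,\qquad v=\log\det H.
\]
A change of basis alters $v$ by a constant, so $\nabla v$ is a well-defined invariant vector field. The matrix $H$ is the restriction to the span of the $\xi_a$ of the inner product dual to $|Z|^2$. So \eqref{mono} gives
\begin{equation}\label{vr}
-2j/r\leq\la\nabla v,\nabla r\ra\leq0.
\end{equation}

Locally, complete the $\theta_a$ to harmonic coordinates, and approximate these on the lifts. By the proof of Lemma \ref{harm}, the matrices $H$ converge in $C^0\cap W^{1,2}$ and the Hessians converge in $L^2$. Bochner's formula and pinching therefore give, in the limit,
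\[
\Delta v\geq2j\e\bar\cR+Q\,dV.
\]
Here $Q$ is an integrable function which, in a basis for which $H$ is the identity at the point in question, equals
\[
Q=2\sum_a|\nabla^2\theta_a|^2-\sum_{a,b}|\nabla H_{ab}|^2.
\]
The functions $H_{ab}$ are $\fn$-invariant, and the vectors $\nabla\theta_a$ are tangent to the orbits. So $\nabla H_{ab}$ is orthogonal to every $\nabla\theta_c$. Let $e$ run through an orthonormal basis of their orthogonal complement. Almost everywhere,
\begin{align*}
\sum_{a,b}|\nabla H_{ab}|^2&=\sum_{a,b,e}\big(\nabla^2\theta_a(e,\nabla\theta_b)+\nabla^2\theta_b(e,\nabla\theta_a)\big)^2\\
&\leq4\sum_{a,b,e}\nabla^2\theta_a(e,\nabla\theta_b)^2\leq2\sum_a|\nabla^2\theta_a|^2.
\end{align*}
Thus $Q\geq0$.

Let $\phi$ increase linearly from $0$ to $1$ on $[s,2s]$, equal $1$ on $[2s,1/s]$, and decrease linearly to $0$ on $[1/s,2/s]$. Apply Lemma \ref{integ}(b) to $\phi(r)\nabla v$. By \eqref{vr}, the outer annulus contributes with a favourable sign, so
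\[
2j\e\int_X\phi\,\bar\cR\leq-\int_X\phi'\la\nabla v,\nabla r\ra\,d\mu\leq\frac{2j}{s^2}\,\mu(B_{2s}).
\]
By \eqref{vol}, the right side tends to zero with $s$. Hence $\bar\cR=0$ over $X^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Take the blow-down of Proposition \ref{key}, with scales $s_i$. In Lemma \ref{flat} we must have $m\geq3$, and therefore
\begin{equation}\label{ktwo}
k\geq2.
\end{equation}
Flatness and Lemma \ref{integ}(a) give $s_i^2\big(\cM(2s_i)-\cM(s_i)\big)/V(s_i)\to0$. Lemma \ref{lower}(b) now gives $\Theta(s_i)\to0$.
\end{proof}

It remains to run the monotonicity formula on a second flat blow-down, this time normalising the curvature by its own size.

\begin{proof}[Proof of Theorem \ref{strong}]
The function $\Theta$ is continuous, and it is positive on some interval $[s_0,\infty)$. By Theorem \ref{small}, there are $s_i\to\infty$ such that
\begin{equation}\label{record}
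\Theta(s_i)\to0,\qquad \Theta(s)\geq\Theta(s_i)\quad\text{for }s\in[s_0,s_i].
\end{equation}
The corresponding blow-down is flat over $B_1\setminus\{o\}$, so Lemma \ref{flat} applies. By \eqref{ktwo}, its integer $m$ is at least $2$.

On the lifts over $B_1\setminus\{o\}$, the measures $\Theta(s_i)^{-1}G\,dV$ of $M_i$ are locally bounded. They subconverge to an invariant tensor-valued measure $\bar G\geq0$. It satisfies \eqref{alg}, with $\cR$ replaced by $\lambda=\frac2{n-2}\tr\bar G$.

By \eqref{ktwo} and Lemma \ref{lower}(b), we have $\cM(s)\leq\vartheta\cM(2s)$ for all large $s$, with a fixed $\vartheta<1$. So no mass is lost into the vertex. By \eqref{record} and Lemma \ref{flat}, for almost every small $s$,
\begin{equation}\label{below}
\lambda(B_s\setminus\{o\})=\lim_{i\to\infty}\frac{\cM(ss_i)}{\cM(s_i)}\geq\frac{\mu(B_s)}{s^2}\geq cs^{m-2}.
\end{equation}

We claim that $\bar G$ is divergence free. Let $U$ be a small ball in a flat chart, with Euclidean coordinates $x$, and let $q\in U$. On the lifts take $q_i\to q$ and $w_i=\frac12d(q_i,\cdot)^2$. Since $\nabla^2w_i\leq g$, $G\geq0$ and $\dv G=0$,
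\[
\int\chi\tr G+G(\nabla\chi,\nabla w_i)\geq0\qquad\text{for }0\leq\chi\in C^1_c(U).
\]
Minimising geodesics of uniformly H\"older metrics are uniformly $C^{1,\alpha}$ for some $\alpha>0$ \cite{LY}. Hence $\nabla w_i\to x-q$ uniformly, off null sets. In the limit, the distribution $D=\dv\bar G$ satisfies $(x-q)\cdot D\leq0$ on $U$, for every $q\in U$. Taking differences shows that $D$ is a measure, say $D=e|D|$ with $|e|=1$. For $|D|$-almost every $x$ we then have $(x-q)\cdot e(x)\leq0$ for all $q\in U$, which is impossible. So $D=0$, as claimed.

Lemma \ref{integ}(b), applied to $\phi(r)\bar G(\nabla u)$, now gives
\begin{equation}\label{var}
\int_X\phi\,\la\bar G,\nabla^2u\ra=-\int_Xr\phi'\,\bar G(\nabla r,\nabla r)
\end{equation}
for every $\phi$ compactly supported in a small interval $(0,s_*)$. We may also let $\phi$ be constant near $0$. Indeed, cutting off at radius $\sigma$ costs at most $C\lambda(B_{2\sigma}\setminus\{o\})$, which tends to zero with $\sigma$.

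Put $\nu=\la\bar G,\Pi\ra$ and $F(s)=\nu(B_s\setminus\{o\})$. By \eqref{alg} and Lemma \ref{flat},
\[
\nu\geq\e\lambda,\qquad \nu\geq(m-2+2\e)\,\bar G(\nabla r,\nabla r),\qquad \la\bar G,\nabla^2u\ra\geq(1-Cr)\nu.
\]
After reducing $s_*$, identity \eqref{var} with non-increasing $\phi$ therefore gives $sF'\geq(m-2+\e)F$ on $(0,s_*)$, in the sense of distributions. Hence
\[
\e\lambda(B_s\setminus\{o\})\leq F(s)\leq Cs^{m-2+\e}
\]
for small $s$. This contradicts \eqref{below} as $s\to0$.

Therefore $\cR$ vanishes outside $K$. As the sectional curvature is non-negative, $g$ is flat there.
\end{proof}

\end{document}
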